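# Hörmander's theorem without noise: a differential excitation approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** The long-run distribution of the state of a smooth nonlinear system of order $n$ driven by a deterministic input is studied. Under Hörmander's bracket condition, this distribution is shown to have a density for every bounded solution, as soon as the input and its first $300n^3$ derivatives have a joint density in time. Sums of sufficiently many sinusoids with rationally independent frequencies have this property. As an application, an explicit input is obtained which guarantees persistency of excitation for all such systems and all nondegenerate regressors. No noise, analyticity or knowledge of the model is required.

## I. Introduction

This paper uses differential excitation to answer an input design question for nonlinear systems. Which inputs, selected without knowing the plant, make nonlinear functions of its state persistently exciting?

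For linear systems the answer is classical. It is given by spectral lines in [6] and by the fundamental lemma in [21] (see [5], [16] for converses). For nonlinear systems, excitation can in general only be checked after the experiment. This open problem is discussed in [2], where a priori designs are given for discrete-time Hammerstein systems and for flat systems with particular regressors. Other results need a triangular structure [14] or a condition computed from a polynomial model [15]. The universal inputs of [19], [20] rely on analyticity. The smooth case has an additional difficulty: every closed set is the zero set of a smooth function. The state must therefore be prevented from concentrating on any closed set of zero volume, including fractal ones.

White noise achieves this. By Hörmander's theorem [13], the stationary laws of a diffusion satisfying the bracket condition have densities. Densities have also been obtained for rough Gaussian inputs [7], [12] and for random switching [3], [4]. These proofs exploit the randomness left in the input once the initial state is known. A sum of sinusoids offers no such guarantee, since in steady state the plant and the phases of the input are dependent.

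The starting point here is the work of Afri, Andrieu, Bako and Dufour [1] on Luenberger observers for linear systems with unknown parameters. They read excitation from finitely many derivatives of the input at a single instant. They then obtain a rank property by showing that a rank defect would impose a low-order relation on these derivatives.

This idea is used below to prove a deterministic version of Hörmander's theorem: *if the vector $(u,\dot u,\dots,u^{(N)})$, with $N=300n^3$, has an absolutely continuous distribution in time, then so has every bounded solution of every bracket generating system of order $n$.* For instance, the signal
$$u(t)=\sum_{k\ge1}2^{-k}\cos(t/\pi^k)\tag{1}$$
works for all single-input systems of all orders. To my knowledge, no general density theorem was available for quasi-periodic inputs. The order $300n^3$ is not claimed to be optimal.

Several other known ideas enter the proof. Controllability of the linearization along generic inputs is due to Sontag [18] and Coron [8]. Obtaining a density from a short-time approximation comes from [10], [11]. Moment bounds are combined with a union bound over initial points, as in [9]. The underlying geometric question is of Kakeya type, and sharp results for families of planar curves are found in [22], [23].

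The paper has two parts. Section II establishes the density theorem. Section III applies it to input design. The three longer proofs are in the appendix.

**Notations:**

- $\bar u^{(d)}=(u,\dot u,\dots,u^{(d)})$, and smooth means $C^\infty$.
- $\mathrm{Leb}$ is Lebesgue measure. Null sets and densities refer to it.
- $|\cdot|$ is the Euclidean norm and $\hat g(\xi)=\int g(x)e^{-\mathrm i\xi\cdot x}dx$.
- $[X,Y]=(\partial Y/\partial x)X-(\partial X/\partial x)Y$.
- $N=300n^3$, $J=18n^2$ and $M=m(N+1)$, where $m$ is the number of inputs.

## II. Existence of a density for the state

### A. Problem statement

The system considered is
$$\dot x=f(x,u)=f_0(x)+\sum_{j=1}^m u_jf_j(x),\tag{2}$$
where $f_0,\dots,f_m$ are smooth vector fields on an open set $\mathcal X\subset\mathbb R^n$. A *trajectory* is a smooth pair $(x,u)$ satisfying (2) on an interval. The following is assumed throughout.

**Assumption 1 (Bracket condition).** The Lie algebra generated by $f_0,\dots,f_m$ spans $\mathbb R^n$ at every point of $\mathcal X$.

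Consider a uniformly bounded family of continuous signals on $[0,\infty)$. A *limit law* of this family is a weak limit of measures
$$\frac1{T_k}\int_{t_k}^{t_k+T_k}\delta_{s_k(t)}\,dt,\qquad t_k\ge0,\quad T_k\to\infty,\tag{3}$$
where each $s_k$ belongs to the family. The family may consist of one signal.

**Definition 1 (Diffusely exciting input).** A smooth input $u:[0,\infty)\to\mathbb R^m$ is *diffusely exciting of order $d$* if $u$ and each of its derivatives are bounded, and every limit law of $\bar u^{(d)}$ has a density.

The aim is to transfer this property from the input to the state. To this end, it is shown that a trajectory can spend positive time in a null set of states only while $\bar u^{(N)}$ lies in a corresponding null set.

The derivatives of the input are treated as parameters. For $a=(a_0,\dots,a_N)\in\mathbb R^M$, let $\Phi(t,x,a)$ be the solution of (2) starting from $x$ with the input $\sum_i a_it^i/i!$. Define
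$$\Psi=\frac{\partial\Phi}{\partial x},\qquad \beta_j=\Psi^{-1}f_j(\Phi),\quad j=1,\dots,m.$$
The arguments $(x,a)$ are omitted when they are fixed. If the input is perturbed by $(p_1,\dots,p_m)$, the first-order variation of $\Phi(t)$ is
$$\Psi(t)\sum_{j=1}^m\int_0^t\beta_j(\sigma)p_j(\sigma)\,d\sigma.\tag{4}$$

### B. Regularity of the linearized system

The first step is a rank property for (4), in the spirit of [17].

**Definition 2 (Regular pair).** A pair $(x,a)\in\mathcal X\times\mathbb R^M$ is *regular*, with indices $\rho_1,\dots,\rho_m\in\{0,\dots,n\}$, if:

- **(R1)** for each $j$, the vectors $\beta_j^{(i)}(0)$, $0\le i<\rho_j$, are independent, and their span $W_j$ contains $\beta_j^{(i)}(0)$ for all $i\le N$;
- **(R2)** $W_1+\dots+W_m+\mathbb R f(x,a_0)=\mathbb R^n$.

**Proposition 1 (Regularity).** *There is a Borel null set $Z_0\subset\mathbb R^M$ with the following property. Along any trajectory, for all but countably many $t$, either $\bar u^{(N)}(t)\in Z_0$ or $(x(t),\bar u^{(N)}(t))$ is regular.*

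The proof is in Appendix A. It is a nonlinear version of the argument behind [1, Proposition 4].

### C. Averaging along the solutions

The second step shows that a rapidly oscillating function has a small average along most solutions. The excluded set of parameters must not depend on the initial state, because nothing is known about how $x(t)$ depends on $\bar u^{(N)}(t)$.

**Proposition 2 (Averaging).** *Let $\mathcal K$ be a compact set of regular pairs having the same indices. There are $C,\tau_0>0$ such that the following holds for $0<\tau\le\tau_0$. Let $g$ be a real Schwartz function on $\mathbb R^n$ with*
$$|g|\le1,\qquad|\nabla g|\le\tau^{-N},\qquad\hat g(\xi)=0\ \text{ for }|\xi|<\tau^{1-N}.\tag{5}$$
*Then there is a closed set $B\subset\mathbb R^M$ with $\mathrm{Leb}(B)\le C\tau$ such that*
$$\left|\int_0^sg(\Phi(t,x,a))\,dt\right|\le C\tau^{1+1/J}\tag{6}$$
*for all $s\in[0,\tau]$ and all $(x,a)\in\mathcal K$ with $a\notin B$.*

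The proof is in Appendix B.

### D. Construction of the exceptional set

Applying Proposition 2 at every dyadic scale gives the following result, proved in Appendix C.

**Theorem 1 (Transfer of null sets).** *For every null set $A\subset\mathbb R^n$ there is a Borel null set $Z\subset\mathbb R^M$ such that, along every trajectory of (2) and for almost every $t$,*
$$x(t)\in A\quad\Longrightarrow\quad\bar u^{(N)}(t)\in Z.$$

**Remark 1.** Derivatives cannot be dispensed with, even for $\dot x=u$ in the plane. A Besicovitch set is null, but it contains a segment in every direction. Every velocity is thus attained for a positive time inside it.

### E. Existence of the density

**Theorem 2 (Hörmander's theorem without noise).**

1. *Let $(x,u)$ be a stationary random process on $[0,\infty)$ whose paths are trajectories of (2). If $\bar u^{(N)}(0)$ has a density, then $x(0)$ has a density.*
2. *Let $u$ be diffusely exciting of order $N$ and let $K\subset\mathcal X$ be compact. Then every limit law of the family of solutions of (2) which remain in $K$ for $t\ge0$ has a density.*

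*Proof.* 1) Let $A$ be a Borel null set and let $Z$ be given by Theorem 1. Every path satisfies
$$\int_0^1\mathbf 1_A(x(t))\,dt\le\int_0^1\mathbf 1_Z(\bar u^{(N)}(t))\,dt.$$
Taking expectations and using stationarity gives $\mathbb P(x(0)\in A)\le\mathbb P(\bar u^{(N)}(0)\in Z)=0$.

2) Let $\nu$ be the limit of (3) for solutions $s_k=x_k$. Let $\mathcal H$ be the set of trajectories $(x,v)$ on $[0,\infty)$ with $x(t)\in K$ and $|v^{(i)}(t)|\le\sup|u^{(i)}|$ for all $t$ and $i$. By the Arzelà–Ascoli theorem, $\mathcal H$ is compact and metrizable for locally uniform convergence of all derivatives. Time shifts act continuously on it.

Average the Dirac masses at $(x_k(t+\cdot),u(t+\cdot))$ over $t\in[t_k,t_k+T_k]$. A subsequence of these averages converges to a probability measure on $\mathcal H$, which is shift invariant because $T_k\to\infty$. Under this measure, $x(0)$ has law $\nu$, and the law of $\bar v^{(N)}(0)$ is a limit law of $\bar u^{(N)}$. Item 1 applies. ∎

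**Remark 2.** In item 1 the solution need not be adapted to the input. The result applies, for example, to smooth stationary Gaussian inputs with independent channels whose spectral measures have infinite support. This includes band-limited noise, whose future is determined by its past.

## III. Application to input design problems

### A. Generation of diffusely exciting inputs

The generator is a bank of oscillators, as in [1], now with an arithmetic condition on the frequencies:
$$u_j(t)=\sum_k\alpha_{jk}\cos(\omega_{jk}t+\vartheta_{jk}),\qquad j=1,\dots,m.\tag{7}$$

**Lemma 1 (Multisine inputs).** *Suppose each sum in (7) has at least $d+1$ terms, possibly infinitely many. Suppose the amplitudes are nonzero and absolutely summable, and the whole family $(\omega_{jk})$ is bounded and linearly independent over $\mathbb Q$. Then $u$ is diffusely exciting of order $d$, whatever the phases.*

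*Proof.* Each derivative of $u$ is bounded. Moreover $\bar u^{(d)}(t)=\Gamma(\theta(t))$, where $\theta_{jk}(t)=\omega_{jk}t+\vartheta_{jk}$ and $\Gamma$ is continuous on a torus of finite or countable dimension. The flow on this torus is uniquely ergodic. Hence the only limit law is the image of Haar measure under $\Gamma$.

The channels are independent under Haar measure, and adding an independent random vector preserves the existence of a density. It is therefore enough to treat one channel with $d+1$ terms. The Jacobian matrix of $\Gamma$ then has entries
$$\alpha_k\omega_k^l\cos\big(\theta_k+(l+1)\pi/2\big),\qquad 0\le k,l\le d.$$
In its determinant, the coefficient of $e^{\mathrm i\sum_k\theta_k}$ is a nonzero multiple of the Vandermonde determinant of the $\omega_k$. The determinant is thus a nonzero trigonometric polynomial. So $\Gamma$ is a local diffeomorphism outside a null set, and the image measure has a density. ∎

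Since $\pi$ is transcendental, the input (1) is diffusely exciting of every order.

### B. Persistency of excitation

**Definition 3 (Nondegenerate regressor).** A map $\varphi:\mathcal X\to\mathbb R^q$ is a *nondegenerate regressor* if it is Borel, locally bounded and continuous almost everywhere, and if $\{x:\ c\cdot\varphi(x)=0\}$ is null for each $c\ne0$.

Linearly independent analytic functions on a connected domain form a special case. In general no differentiability is asked, and the zero sets may be fractal.

**Theorem 3 (A priori excitation).** *Let $u$ be diffusely exciting of order $300n^3$, for instance as in Lemma 1. Let $K\subset\mathcal X$ be compact.*

1. *The $\omega$-limit set of every solution of (2) remaining in $K$ has positive Lebesgue measure.*
2. *For every nondegenerate regressor $\varphi$ there is $T>0$ such that every solution remaining in $K$ satisfies*
$$\int_t^{t+T}\varphi(x(s))\varphi(x(s))^\top ds\ge I_q\qquad\forall t\ge0.$$

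*Proof.* A bounded solution has at least one limit law, and this law is carried by its $\omega$-limit set. Item 1 follows from Theorem 2.

If item 2 fails, there are solutions $x_k$, times $t_k$ and unit vectors $c_k$ with
$$\frac1k\int_{t_k}^{t_k+k}\big(c_k\cdot\varphi(x_k(s))\big)^2ds<\frac1k.$$
Along a subsequence, $c_k\to c$ and the corresponding measures (3) converge to some $\nu$, which has a density by Theorem 2. The map $\varphi$ is bounded on $K$ and continuous $\nu$-almost everywhere. Passing to the limit gives $\int(c\cdot\varphi)^2d\nu=0$. Then $\nu$ is carried by a null set, a contradiction. ∎

The input depends neither on the vector fields nor on the number of regressors, and its amplitude may be arbitrarily small. Some condition on $\varphi$ is necessary: if $c\cdot\varphi$ vanishes on a ball, a suitably scaled and translated stable linear system stays in that ball.

**Remark 3.** A system $\dot x=F(x,u)$ which is not affine in $u$ takes the form (2) with state $(x,u)$ and input $\dot u$. If this extended system satisfies Assumption 1, excitation of order $300(n+m)^3+1$ gives the same conclusions for $(x,u)$ and for regressors $\varphi(x,u)$.

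**Remark 4.** The order has to grow with $n$. Drive a stable controllable single-input linear system of order $n\ge2$ by $n-1$ sinusoids as in Lemma 1. This input is diffusely exciting of order $n-2$. The state converges to a smooth image of an $(n-1)$-dimensional torus, which is null. The least order valid in Theorem 2 therefore lies between $n-1$ and $300n^3$.

## IV. Conclusions

The bracket condition was shown to produce a density for the state without any noise. It is enough that finitely many derivatives of the input have a joint density in time. This gives an explicit, model-free solution of the persistency of excitation problem for bounded solutions of smooth bracket generating systems in continuous time. The optimal order of excitation, the regularity of the density and an effective bound on the window $T$ are not determined here.

## Appendix

### A. Proof of Proposition 1

A property is said to hold *nearly everywhere* (n.e.) on $E\subset\mathbb R$ if it fails on at most a countable subset. Two facts are used.

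**(F1)** If a differentiable function vanishes n.e. on $E$, so does its derivative. Indeed, a subset of $\mathbb R$ has only countably many isolated points.

**(F2)** Let $v_1,\dots,v_\rho$ be smooth, pointwise independent vector functions. Let $\Pi$ be the orthogonal projector onto the orthogonal complement of their span. If $\Pi\dot v_k=0$ for all $k$ at some time, then $\dot\Pi=0$ at that time.

To see (F2), differentiate $\Pi v_k=0$. This gives $\dot\Pi v_k=0$, so $\dot\Pi=\dot\Pi\Pi$, and $\dot\Pi=\Pi\dot\Pi$ by symmetry. Differentiating $\Pi^2=\Pi$ then gives $\dot\Pi=2\dot\Pi$.

**Step 1: Definition of $Z_0$.** Let $\mathcal Y$ be the smallest set of vector fields which contains $f_1,\dots,f_m$ and is stable under $Y\mapsto[f_k,Y]$ for $0\le k\le m$. It is countable. Together with $f_0$, it spans the Lie algebra of Assumption 1. Consider the equations
$$\dot x=f(x,u),\qquad\dot P=-\frac{\partial f}{\partial x}(x,u)^\top P\tag{8}$$
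and, for $Y\in\mathcal Y$, the relation
$$P\cdot[f_0,Y](x)+\sum_{k=1}^mu_k\,P\cdot[f_k,Y](x)=0.\tag{9}$$

Fix $Y$ and $j\ge1$, and let $v$ collect the inputs other than $u_j$. On the open set where $P\cdot[f_j,Y](x)\ne0$, relation (9) reads $u_j=b_0(x,P,v)$ with $b_0$ smooth. Define $b_{l+1}(x,P,\bar v^{(l+1)})$ as the total derivative of $b_l$ along (8), with $u_j$ replaced by $b_0$. The smooth map
$$(x,P,\bar v^{(N)})\mapsto(b_0,\dots,b_N,\bar v^{(N)})$$
has a domain of dimension $2n+(m-1)(N+1)<M$. Its image, viewed as a set of values of $\bar u^{(N)}$, is therefore a $\sigma$-compact null set. Let $Z_0$ be the union of these images over all $(Y,j)$.

**Step 2: Property (R1).** Fix a trajectory. Let $R(t)$ be a fundamental matrix of its linearization and let $\gamma_j(t)=R(t)^{-1}f_j(x(t))$. For $i\le N$, the vector $\beta_j^{(i)}(0)$ attached to $(x(t),\bar u^{(N)}(t))$ equals $R(t)\gamma_j^{(i)}(t)$. Indeed, both are the same expression in $x(t)$ and the derivatives of $u$ of order less than $i$.

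Fix $j$. For $0\le\rho\le n$, let $D_\rho$ be the set of times at which $\gamma_j,\dots,\gamma_j^{(\rho-1)}$ are independent and their span contains $\gamma_j^{(\rho)}$. These sets cover the time interval. Let $\Pi$ be the projector associated with these $\rho$ vectors. By (F2), $\dot\Pi=0$ on $D_\rho$. Starting from $\Pi\gamma_j^{(\rho)}=0$, induction and (F1) give $\Pi\gamma_j^{(i)}=0$ n.e. on $D_\rho$ for all $i$.

Hence (R1) holds n.e. Moreover, if $W(t)$ denotes the span of all the $\gamma_j^{(i)}(t)$ with $i\ge0$ and $1\le j\le m$, then n.e.
$$R(t)W(t)=W_1+\dots+W_m.\tag{10}$$

**Step 3: Property (R2).** Select finitely many of the functions $\gamma_j^{(i)}$. Let $E$ be the set of times at which they form a basis of $W(t)$ and $\bar u^{(N)}(t)\notin Z_0$. There are countably many selections, so it suffices to prove (R2) n.e. on $E$.

Let $\Pi$ be the projector associated with the selection. By (F2), $\dot\Pi=0$ on $E$. For fixed $c\in\mathbb R^n$, set $P=R^{-\top}\Pi c$. At every point of $E$, equations (8) hold and $P\cdot f_j(x)=0$ for $j\ge1$.

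Suppose that $P\cdot Y(x)=0$ n.e. on $E$ for some $Y\in\mathcal Y$. By (F1) and (8), relation (9) holds n.e. on $E$. For $j\ge1$, let $E'$ be the part of $E$ where $P\cdot[f_j,Y](x)\ne0$. Then $u_j=b_0$ n.e. on $E'$. Repeated use of (F1) gives $u_j^{(l)}=b_l$ for all $l\le N$, so $\bar u^{(N)}\in Z_0$ n.e. on $E'$. By the definition of $E$, the set $E'$ is countable.

Thus $P\cdot[f_j,Y](x)=0$ n.e. on $E$ for $j\ge1$, and also for $j=0$ by (9). By induction, $P\cdot Y(x)=0$ n.e. on $E$ for all $Y\in\mathcal Y$.

Letting $c$ run through a basis shows that, n.e. on $E$, all the vectors $Y(x(t))$ belong to the space (10). So does $f(x,u)-f_0(x)$. Assumption 1 now gives (R2). ∎

### B. Proof of Proposition 2

Below, $c$ and $C$ are positive constants depending only on the system and on $\mathcal K$, and $\tau$ is small. The map $\Phi$ is smooth on a neighbourhood of $\{0\}\times\mathcal K$. Set
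$$r=\tau^{(N+1)/2},\qquad\ell=\tau^J\le\tau^2/4.$$
The proof has four steps. The problem is first made linear in the parameters. A quantitative rank bound is then proved and turned into a tail estimate. This estimate is finally summed over all initial states.

**Step 1: Linearization.** Divide $\mathbb R^n\times\mathbb R^M$ into cells, each the product of a cube of side $\tau^{N+1}$ and a cube of side $r$. At most $C\tau^{-n(N+1)}r^{-M}$ cells meet $\mathcal K$. Fix one of them and a point $(x_*,a_*)\in\mathcal K$ in it. When written without arguments, $\Phi,\Psi,\beta_j,W_j$ refer to this point. Let $\pi_j$ be the orthogonal projector onto $W_j$.

To $h=(h^0,h')\in\mathbb R^{N+1}\times\mathbb R^M$, associate polynomials $p_0,\dots,p_m$ of degree at most $N$. The derivatives of $p_0$ at $0$ are given by $h^0$, and those of $(p_1,\dots,p_m)$ by $h'$. Define
$$y(t,h)=\Phi(t)+\dot\Phi(t)p_0(t)+\Psi(t)\sum_{j=1}^m\int_0^t\pi_j\beta_j(\sigma)p_j(\sigma)\,d\sigma.\tag{11}$$
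The auxiliary polynomial $p_0$ is a change of time. It supplies the direction $f$ in (R2).

Let $(x,a)$ be in the cell, let $h'=a-a_*$, and take any $h^0\in[-r,r]^{N+1}$. By (R1), $|\beta_j-\pi_j\beta_j|\le C\tau^{N+1}$ on $[0,\tau]$. Taylor's formula, (4) and $r^2=\tau^{N+1}$ then give
$$|\Phi(t+p_0(t),x,a)-y(t,h)|\le C\tau^{N+1},\qquad0\le t\le\tau.$$
The substitution $t\mapsto t+p_0(t)$ has derivative $1+O(r)$ and moves endpoints by $O(r)$. It therefore changes the integral in (6) by at most $Cr\le C\tau^2$. Let $s_*$ be the largest multiple of $\tau^2$ not exceeding $s$. With (5), it follows that
$$\left|\frac1\tau\int_0^sg(\Phi(t,x,a))\,dt-S(h)\right|\le C\tau,\qquad S(h)=\frac1\tau\int_0^{s_*}g(y(t,h))\,dt.\tag{12}$$

**Step 2: A rank bound.** Let $\Delta\subset[0,s_*]^J$ be the set of tuples whose entries are pairwise at distance at least $\tau^2$. Take $(t_1,\dots,t_J)$ and $(t_{J+1},\dots,t_{2J})$ in $\Delta$, and suppose that
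$$\operatorname{dist}\big(t_1,\{0,t_{J+1},\dots,t_{2J}\}\big)\ge\ell.\tag{13}$$
The claim is that, for all $\xi_1,\dots,\xi_{2J}\in\mathbb R^n$, the linear form
$$L(h)=\sum_{k=1}^{2J}\xi_k\cdot\big(y(t_k,h)-\Phi(t_k)\big)$$
satisfies
$$|L|\ge c\,|\xi_1|\,\tau^{8nJ}.\tag{14}$$

All the other $t_k$ are at distance at least $\ell$ from $t_1$, and at most one of them is at distance less than $\tau^2/2$. Also, $\Psi(t_1)=I+O(\tau)$ and $\dot\Phi(t_1)=\dot\Phi(0)+O(\tau)$. The projectors $\pi_j$ are continuous on $\mathcal K$, since the indices are constant there. By (R2) and compactness, one of the two cases below occurs.

In each case $L$ is tested on a single monic polynomial of degree at most $2nJ\le N$ with roots in $[0,\tau]$, the other polynomials being zero. For such a choice $|h|\le C$.

*Case 1: $|\xi_1\cdot\dot\Phi(t_1)|\ge c|\xi_1|$.* Take $p_0(t)=\prod_{k\ne1}(t-t_k)$. Then $|L(h)|\ge c|\xi_1|\,\ell\,(\tau^2/2)^{2J-2}$, which gives (14).

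*Case 2: $|\pi_j\Psi(t_1)^\top\xi_1|\ge c|\xi_1|>0$ for some $j$.* When only $p_j$ is nonzero,
$$L(h)=\int_0^\tau q(\sigma)p_j(\sigma)\,d\sigma,\qquad q=e\cdot\beta_j,\qquad e(\sigma)=\sum_{k:\,t_k>\sigma}\pi_j\Psi(t_k)^\top\xi_k.$$
The function $e$ takes values in $W_j$. It is constant between consecutive $t_k$ and vanishes after the last one.

For any nonzero $e_0\in W_j$, (R1) and compactness give an integer $i\le n-1$ with $|e_0\cdot\beta_j^{(i)}(0)|\ge2c|e_0|$. Since $\tau$ is small,
$$|e_0\cdot\beta_j^{(i)}(\sigma)|\ge c|e_0|\qquad\text{on }[0,\tau].\tag{15}$$
By Rolle's theorem, $e_0\cdot\beta_j$ has at most $n-1$ zeros in $[0,\tau]$.

Mark the points $t_k$, and the zeros of $q$ on the intervals where $e\ne0$. There are at most $2nJ$ marked points. At most $2+3(n-1)\le3n$ of them lie at distance less than $\tau^2/2$ from $t_1$. On each interval they cut out, $q$ is positive, negative or identically zero. Choose some of the marked points as the simple roots of $p_j$, in such a way that $qp_j$ does not change sign. Then
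$$|L(h)|=\int_0^\tau|q||p_j|.$$

The jump of $e$ at $t_1$ has norm at least $c|\xi_1|$. Hence, on one of the intervals $(t_1-\ell,t_1)$ and $(t_1,t_1+\ell)$, the function $e$ is a constant of norm at least $c|\xi_1|/2$. Call this interval $I$. It lies in $[0,\tau]$, by (13) and because $e$ vanishes after the last $t_k$. Two lower bounds hold on $I$.

- Outside a set of measure $\ell/4$, each of the nearby roots of $p_j$ is at distance at least $\ell/(24n)$. The remaining roots are at distance at least $\tau^2/4$. There, $|p_j|\ge c\,\ell^{3n}\tau^{4nJ}$.
- Outside a set of measure $\ell/4$, $|q|\ge c|\xi_1|\ell^{n-1}$. Indeed, with $i$ as in (15), any subset of $I$ of measure at least $\ell/4$ contains $i+1$ points at mutual distance at least $\ell/(8n)$. The divided difference of $q$ at these points is a value of $q^{(i)}/i!$. So $|q|\ge c|\xi_1|\ell^{i}$ at one of them.

Both bounds hold on a set of measure at least $\ell/2$. Therefore $|L(h)|\ge c|\xi_1|\ell^{4n}\tau^{4nJ}$, which is (14).

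**Step 3: A tail estimate.** Fix a probability density $w$ on $\mathbb R^{N+1+M}$ which is continuous, is positive on $[-1,1]^{N+1+M}$, and has its Fourier transform supported in the unit ball. The normalized squared modulus of the Fourier transform of a narrow nonnegative bump is such a density. Let $h$ be random, with $h/r$ of density $w$. Define
$$U(h)=\tau^{-J}\int_\Delta\prod_{k=1}^Jg(y(t_k,h))\,dt_1\cdots dt_J.$$
The complement of $\Delta$ in $[0,s_*]^J$ has measure at most $J^2\tau^{J+1}$, so
$$|S^J-U|\le J^2\tau.\tag{16}$$

Write $\mathbb E\,U^2$ as an integral over $\Delta\times\Delta$. By Fourier inversion, the integrand is
$$\mathbb E\prod_{k=1}^{2J}g(y(t_k,h))=(2\pi)^{-2nJ}\int\Big(\prod_{k=1}^{2J}\hat g(\xi_k)e^{\mathrm i\xi_k\cdot\Phi(t_k)}\Big)\,\mathbb E\,e^{\mathrm iL(h)}\,d\xi.$$
Suppose (13) holds and $\hat g(\xi_1)\ne0$. Then (5) and (14) give
$$r|L|\ge c\,\tau^{(N+1)/2+1-N+8nJ}=c\,\tau^{3/2-6n^3}>1,$$
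so $\mathbb E\,e^{\mathrm iL(h)}=0$. The integrand therefore vanishes under (13). The same is true with any of $t_2,\dots,t_J$ in place of $t_1$.

Consequently the integrand, which is bounded by $1$, is nonzero only if each of $t_1,\dots,t_J$ is within $\ell$ of $\{0,t_{J+1},\dots,t_{2J}\}$. This gives
$$\mathbb E\,U^2\le\big(2(J+1)\ell/\tau\big)^J\le C\tau^{J(J-1)}.$$
Let $\eta=(2J^2\tau)^{1/J}$. By (16), $|S|\ge\eta$ implies $|U|\ge\tau$. Hence
$$\mathbb P(|S|\ge\eta)\le C\tau^{J(J-1)-2}.\tag{17}$$

**Step 4: Conclusion.** For a given cell and a given $s_*$, consider the closed set of those $a\in a_*+[-r,r]^M$ for which $|S(h^0,a-a_*)|\ge\eta$ for every $h^0\in[-r,r]^{N+1}$. By (17) and the lower bound on $w$, its measure is at most $Cr^M\tau^{J(J-1)-2}$.

Let $B$ be the union of these sets over the cells meeting $\mathcal K$ and over the at most $2/\tau$ values of $s_*$. Then
$$\mathrm{Leb}(B)\le C\tau^{J(J-1)-3-n(N+1)}=C\tau^{24n^4-18n^2-n-3}\le C\tau.$$
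If $(x,a)\in\mathcal K$ and $a\notin B$, some $h^0$ gives $|S(h^0,a-a_*)|<\eta$. Inequality (6) now follows from (12). ∎

### C. Proof of Theorem 1

The regular pairs with given indices form the intersection of an open set and a closed set, hence a countable union of compact sets. By Proposition 1, and by taking countable unions of null sets, it is enough to prove the following. For a bounded Borel null set $A$ and a set $\mathcal K$ as in Proposition 2, there is a Borel null set $Z$ such that the implication holds at almost every $t$ with $(x(t),\bar u^{(N)}(t))\in\mathcal K$.

**Step 1: Definition of $Z$.** Let $\kappa\ge0$ be smooth and compactly supported, with integral $1$. Let $\psi$ be a real Schwartz function with $\hat\psi=1$ on the unit ball. Write $\kappa_\lambda(x)=\lambda^n\kappa(\lambda x)$, and similarly for $\psi$. Set $\tau_l=2^{-l}$ and $\lambda_l=\tau_l^{-N}$.

For each large integer $i$, choose a bounded open set $O_i\supset A$ of measure so small that $\mathbf 1_{O_i}*\kappa_{\lambda_i}\le2^{-i}$. With the dependence on $i$ omitted, define
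$$F_l=\mathbf 1_{O_i}*\kappa_{\lambda_l},\qquad G_l=F_l-F_{l-1},\qquad g_l=G_l-G_l*\psi_{\tau_l\lambda_l}.$$
The elementary bound $\|\kappa_\lambda*\psi_\mu-\psi_\mu\|_{L^1}\le C\mu/\lambda$ gives
$$|G_l-g_l|\le C\tau_l.\tag{18}$$
Moreover, $g_l/C$ satisfies (5) with $\tau=\tau_l$, for a constant $C$ independent of $i$ and $l$.

Let $B_i$ be the union over $l>i$ of the sets which Proposition 2 associates with these functions. Then $\mathrm{Leb}(B_i)\le C2^{-i}$. By the Borel–Cantelli lemma, $Z=\limsup_iB_i$ is null. It does not depend on any trajectory.

**Step 2: Estimate at one scale.** Fix a trajectory, and a half-open dyadic interval $I_0$ of length at most $1$ whose closure lies in its domain. Fix also an integer $i_0$. Let $E\subset I_0$ be any compact set of times at which
$$x(t)\in A,\qquad(x(t),\bar u^{(N)}(t))\in\mathcal K,\qquad\bar u^{(N)}(t)\notin\bigcup_{i\ge i_0}B_i.$$
By inner regularity of Lebesgue measure, it remains only to show that $\mathrm{Leb}(E)=0$. From now on constants may depend on the trajectory, but not on $i$ or $l$.

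Take $i\ge i_0$ large and $l\ge i$. For each interval $I=[k\tau_l,(k+1)\tau_l)$ meeting $E$, let $t_I=\min(E\cap I)$ and $I^+=I\cap[t_I,\infty)$. Let $E_l$ be the union of these intervals $I^+$. There are at most $2^l$ of them, and
$$E\subset E_{l+1}\subset E_l\subset I_0.$$

By Taylor's formula for $u$ and Gronwall's inequality,
$$\big|x(t)-\Phi\big(t-t_I,x(t_I),\bar u^{(N)}(t_I)\big)\big|\le C\tau_l^{N+1}\qquad\text{on }I^+.$$
For $l>i$, combine this with $|\nabla g_l|\le C\tau_l^{-N}$, (6) and (18). The integral of $G_l(x(t))$ over $I^+$ is then at most $C\tau_l^{1+1/J}$ in absolute value. Summing over the intervals gives
$$\left|\int_{E_l}G_l(x(t))\,dt\right|\le C2^{-l/J}.\tag{19}$$

**Step 3: Conclusion.** Since $F_{l-1}\ge0$ and $E_l\subset E_{l-1}$, inequality (19) implies
$$\int_{E_l}F_l(x(t))\,dt\le\int_{E_{l-1}}F_{l-1}(x(t))\,dt+C2^{-l/J}.$$
Iterating from $l=i$, where $F_i\le2^{-i}$, gives for every $l>i$
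$$\int_EF_l(x(t))\,dt\le2^{-i}+C2^{-i/J}.$$
On $E$, the state belongs to the open set $O_i$, so $F_l(x(t))\to1$ as $l\to\infty$. Thus $\mathrm{Leb}(E)\le2^{-i}+C2^{-i/J}$. Letting $i\to\infty$ proves that $E$ is null. ∎
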